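\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\ar}{ar}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Rational growth in torus bundle groups for arbitrary generating sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $G$ be a group with a finite generating set $S$, which we always close under inverses. The \textbf{growth function} $V(n;S)$ counts the elements of word length at most $n$. The group has \textbf{rational growth} with respect to $S$ if the \textbf{growth series} $\sum V(n;S)X^n$ is a rational function. This property can depend on $S$: Stoll \cite{St96} found both rational and transcendental growth series for the Heisenberg group of dimension 5. A group with rational growth for every finite generating set is called \textbf{panrational}. The main known examples are hyperbolic groups \cite{Ca84}, virtually abelian groups \cite{Be83}, and the integral Heisenberg group of dimension 3 \cite{DS19}.

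For solvable groups of exponential growth, the results we know of concern special generating sets. The solvable Baumslag--Solitar groups have rational growth in their standard generators \cite{Br94,CEG94}. For the torus bundle groups $G_A=\Z^2\rtimes_A\Z$ with $A$ hyperbolic, Putman \cite{Pu06} found a finite-index subgroup that has rational growth for one generating set, and Bregman \cite{Br19} extended this to higher dimensions. When $A=\left[\begin{smallmatrix}0&-1\\1&d\end{smallmatrix}\right]$, rational growth of $G_A$ itself in the standard generators is due to Parry \cite{Pa07} for even $d\ge4$, and to Choi, Ho and Pengitore \cite{CHP20} for odd $d\ge5$. The latter authors conjectured that for every $A\in SL(2,\Z)$ the group $G_A$ has rational growth for some generating set. We prove this conjecture, and we determine exactly when ``some'' can be replaced by ``every''.

\begin{theorem}\label{main}
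Let $A\in GL(2,\Z)$. Call $A$ \textbf{exceptional} if it has determinant $1$ and trace $-2$, and $A\ne-I$.
\begin{enumerate}
\item The group $G_A$ has rational growth with respect to the standard generating set.
\item If $A$ is not exceptional, then $G_A$ has rational growth with respect to every finite generating set.
\item If $A$ is exceptional, then $G_A$ has a finite generating set whose growth series is transcendental.
\end{enumerate}
\end{theorem}

Since $A^2$ is never exceptional, the groups in (3) have panrational subgroups of index two. Thus panrationality is not a commensurability invariant. The hyperbolic case of (2) comes from a more general statement.

\begin{theorem}\label{hyp}
Let $N$ be a finitely generated $\Z[t,t^{-1}]$-module that is annihilated by a Laurent polynomial with no zero on the unit circle. Then every group containing $N\rtimes\langle t\rangle$ with finite index is panrational.
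\end{theorem}

Theorem \ref{hyp} applies to the fundamental group of every closed Sol manifold, and to $\Z^d\rtimes_A\Z$ whenever $A$ has no eigenvalue on the unit circle. It also applies to $BS(1,n)$ for $|n|\ge2$, with the polynomial $t-n$, and to the lamplighter group $E\wr\Z$ for $E$ finite abelian, with the constant polynomial $|E|$.

Several ideas below come from earlier work. Describing elements by Laurent polynomials goes back to Grayson's thesis; see \cite{Pu06,Pa07}. Putman \cite{Pu06} adapted the fellow traveler argument of Neumann and Shapiro \cite{NS95} to this description, and Section \ref{sec:series} follows his scheme. The new ingredients there are Lemmas \ref{visits} and \ref{exchange}, which remove the need for a formula for word length. For unipotent $A$, Stoll \cite{St96} obtained one generating set with rational growth, and Duchin and Shapiro \cite{DS19} treated all generating sets when $G_A$ is the integral Heisenberg group. Our proof for all unipotent $A$ borrows from \cite{DS19} the use of the isoperimetrix and the principle that competing heights differ by linear functions. Part (3) uses generators for which turning a corner costs an extra letter, a device that Bishop and Elder \cite{BE20} used to study geodesic growth.

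Section 2 divides Theorem \ref{main} into cases. Section 3 proves two facts about Laurent polynomials, Section 4 uses them to cut and reassemble geodesics, and Section 5 deduces Theorem \ref{hyp}. Sections 6 and 7 treat the unipotent and the exceptional matrices.

\section{Torus bundle groups}

Write the elements of $G_A$ as pairs $(x,t^n)$ with $x\in\Z^2$, where $txt^{-1}=Ax$. Let $a,b$ be the standard basis of $\Z^2$. The \textbf{standard generating set} is $\{a,b,t\}^{\pm1}$. Put $A_k=\left[\begin{smallmatrix}1&k\\0&1\end{smallmatrix}\right]$. If one eigenvalue of $A$ lies on the unit circle, then both are roots of unity. This leaves four cases.
\begin{enumerate}
\item[(i)] $A$ has finite order. Then $G_A$ is virtually abelian, so it is panrational by \cite{Be83}.
\item[(ii)] $A$ has no eigenvalue on the unit circle. Then Theorem \ref{hyp} applies, using the characteristic polynomial.
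\item[(iii)] $A$ is conjugate in $GL(2,\Z)$ to $A_k$ with $k\ge1$. Then $G_A$ is panrational by Proposition \ref{nil}.
\item[(iv)] $A$ is conjugate to $-A_k$ with $k\ge1$. These are the exceptional matrices, and Proposition \ref{irr} gives part (3).
\end{enumerate}
Only part (1) in case (iv) remains. In the standard Cayley graph, the neighbors of $(x,t^n)$ are $(x,t^{n\pm1})$, $(x\pm A^na,t^n)$ and $(x\pm A^nb,t^n)$. This list is unchanged when $A$ is replaced by $-A$, so the claim follows from case (iii).

\section{Polynomial representatives}

In Sections 3--5, $N$ is as in Theorem \ref{hyp}, $G$ contains $\Gamma=N\rtimes\langle t\rangle$ with finite index, and $\|\cdot\|$ is word length for a fixed finite generating set $S$ of $G$. We write $N$ additively and put $\mathcal R=\Z[t,t^{-1}]$. The norms $|\cdot|_1$ and $|\cdot|_\infty$ refer to coefficients.

Let $P_0$ annihilate $N$ and have no zero on the unit circle. The Laurent expansion of $1/P_0$ on that circle has real, absolutely summable coefficients. Hence $|1-P_1P_0|_1<1$ for some $P_1\in\mathbb Q[t,t^{-1}]$. Clearing denominators, we find that $N$ is annihilated by a polynomial
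\[
P=q-B,\qquad q\in\N,\quad B\in\mathcal R,\quad |B|_1<q .
\]

\begin{lemma}\label{sublinear}
Let $D\subset N$ be finite. A sum of at most $m$ elements of $D$ has word length $o(m)$.
\end{lemma}

\begin{proof}
Let $v\in D$. We have $q^jv=B^jv$, and $B^j$ involves only powers $t^i$ with $|i|=O(j)$. Therefore $\|q^jv\|=O(j|B|_1^j)=o(q^j)$. The sequence $\|mv\|$ is subadditive, so $\|mv\|/m\to0$. Now sum over $v\in D$.
\end{proof}

\begin{lemma}\label{carry}
For every finite $D\subset N$ there is a finite $D'\subset N$ with the following property. If a finite sum $\sum_it^id_i$ with $d_i\in D$ is zero, then $t^{-h}\sum_{i\le h}t^id_i\in D'$ for all $h\in\Z$.
\end{lemma}

\begin{proof}
Every $f\in\mathcal R$ is congruent modulo $P$ to some $f'$ with $|f'|_\infty<q$. Indeed, if a coefficient has absolute value at least $q$, then replacing $\pm qt^i$ by $\pm t^iB$ decreases $|f|_1$. Also $|Pg|_\infty\ge(q-|B|_1)|g|_\infty\ge|g|_\infty$ for every $g$.

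Map the free module $\mathcal R^D$ to $N$ by $e_d\mapsto d$. Since $\mathcal R$ is Noetherian, the kernel has finitely many generators $m_j$. It contains $r=\sum t^ie_{d_i}$. Write $r$ in terms of the $m_j$ and reduce the coefficients modulo $P$. This gives
\[
r=\sum_jf_jm_j+Pg,\qquad |f_j|_\infty<q,\quad g\in\mathcal R^D .
\]
Since $|r|_\infty\le1$, the norm $|Pg|_\infty$ is bounded independently of $r$, and hence so is $|g|_\infty$. Thus $r$ is a combination, with bounded integer coefficients, of translates of the finitely many kernel elements $m_j$ and $Pe_d$. Subtract from $\sum_{i\le h}t^ie_{d_i}$ those terms of the combination that lie entirely in degrees at most $h$. The remainder has bounded coefficients and lies in degrees within a bounded distance of $h$. This leaves finitely many possibilities for $t^{-h}$ times its image in $N$.
\end{proof}

\section{Rewriting procedures}

Choose a set $F\ni1$ of representatives for $\Gamma\backslash G$. Each element of $G$ is uniquely a product $vt^if$ with $v\in N$ and $f\in F$. Let $Y$ be the quotient of the Cayley graph by $N$. It is connected, and its vertices are the pairs $(i,f)$. If $s\in S$ and $fs=vt^jf'$, then $Y$ has a directed edge from $(i,f)$ to $(i+j,f')$, to which we give the \textbf{label} $t^iv\in N$. We call $i$ the \textbf{level} of the vertex $(i,f)$ and of the edges leaving it. Fix $\rho\ge1$ such that each edge changes the level by at most $\rho$.

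The label of a path is the sum of the labels of its edges. Two paths are \textbf{equivalent} if they have the same endpoints and label, and a path is \textbf{geodesic} if no equivalent path is shorter. Words over $S$ correspond to paths from $o=(0,1)$, and two words represent the same element exactly when their paths are equivalent.

Translation by $t$ shifts levels by one and multiplies labels by $t$. In particular, vertices whose levels differ by a bounded amount are joined by a path of bounded length. Also, at the vertex $(i,f)$ there is a closed path with label $t^iv$ and length at most $\|v\|+O(1)$, given by a word for $f^{-1}vf$. We use such paths to correct labels.

\begin{lemma}\label{visits}
There is a constant $K$ such that every geodesic visits each level at most $K$ times.
\end{lemma}

\begin{proof}
Let $M$ be the largest number of visits of a geodesic $\gamma$ to a level. After translating, we may assume that it is attained at level $0$. Fix an integer $L\ge\rho$, and let $\ell\le(2L+1)M$ be the number of edges of $\gamma$ with level in $[-L,L]$. We consider $M\to\infty$ with $L$ fixed.

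Deleting these $\ell$ edges leaves an initial piece and a final piece, both possibly trivial, and at most $2\rho M$ middle pieces. A middle piece is either upper, with both ends within $\rho$ of level $L$, or lower, with both ends within $\rho$ of level $-L$. Form a new path from the initial piece, all the upper pieces, all the lower pieces, and the final piece, in this order, joining them by shortest paths. At most three of the joining paths have length depending on $L$. So their total length is at most $cM+O_L(1)$, with $c$ independent of $L$.

All deleted and added edges have levels bounded in terms of $L$. The label has therefore changed by a sum of $O_L(M)$ elements of a finite set that depends only on $L$. By Lemma \ref{sublinear}, we can restore it by inserting a closed path of length $o_L(M)$ after the initial piece. Since $\gamma$ is geodesic,
\[
\ell\le cM+o_L(M).
\]

Some vertex $y$ of level $0$ is visited at least $M/|F|$ times. Consecutive visits cut out at least $M/|F|-1$ closed subpaths. A subpath that leaves $[-L,L]$ uses at least $L/\rho$ of the $\ell$ edges. Choose $L\ge2c\rho|F|$. Then at least $M/(2|F|)-o(M)$ of the subpaths stay in $[-L,L]$. Their total label is a sum of at most $\ell$ elements of a fixed finite set. By Lemma \ref{sublinear} again, we may delete all of them and insert at $y$ one closed path of length $o(M)$ with that label. For large $M$ this shortens $\gamma$, so $M$ is bounded.
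\end{proof}

Call a path \textbf{tame} if it has at most $K$ edges of each level, counted with multiplicity. Geodesics are tame. For a tame path, the edges of level $i$ have total label $t^id_i$, where $d_i$ lies in a fixed finite set. Let $\ell_h(\gamma)$ be the number of edges of $\gamma$ of level at most $h$.

\begin{lemma}\label{exchange}
There is a constant $C$ such that, if $\gamma$ is geodesic and $\gamma'$ is an equivalent tame path, then $\ell_h(\gamma)\le\ell_h(\gamma')+C$ for all $h$.
\end{lemma}

\begin{proof}
Call a vertex low if its level is at most $h$, and high otherwise. If every vertex of $\gamma$ is high, then $\ell_h(\gamma)=0$. If every vertex of $\gamma'$ is low, then $\ell_h(\gamma')=|\gamma'|\ge|\gamma|$. Assume that neither happens.

Consider the maximal subpaths of $\gamma'$ with only low vertices, together with the maximal subpaths of $\gamma$ with only high vertices. Single vertices are allowed. By tameness there are boundedly many such pieces. Exactly one is an initial segment of its path and exactly one is a final segment, and these two are distinct by our assumption. Every other end of a piece is within $\rho$ of level $h$. We can therefore join all the pieces, by paths of bounded length, into a path $\gamma''$ with the same endpoints as $\gamma$.

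Let $\sum t^id_i=\sum t^id_i'$ be the labels of $\gamma$ and $\gamma'$. The label of $\gamma''$ differs from that of $\gamma$ by $\sum_{i\le h}t^i(d_i'-d_i)$, up to boundedly many labels of edges near level $h$. By Lemma \ref{carry}, the difference is $t^h$ times an element of a fixed finite set. A closed path of bounded length, inserted at a junction, corrects it. Hence
\[
|\gamma|\le\ell_h(\gamma')+\bigl(|\gamma|-\ell_h(\gamma)\bigr)+C.\qedhere
\]
\end{proof}

\section{Growth series in the hyperbolic case}\label{sec:series}

A \textbf{configuration} is a function from $\Z$ to a finite alphabet that takes a distinguished blank value at all but finitely many places. Call a property of configurations \textbf{definable} if it can be expressed in the weak monadic second-order logic of $(\Z,<,0)$. Such formulas may use Boolean connectives and may quantify over integers and finite sets of integers, and hence over configurations.

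We use B\"uchi's theorem \cite{Bu60}, applied after folding $\Z$ onto $\N$. It says that, as $w$ ranges over a definable set of configurations, the words
\[
(w(0),w(-1))\ (w(1),w(-2))\ \cdots,
\]
cut off after the last nonblank pair, form a regular language.

\begin{proof}[Proof of Theorem \ref{hyp}]
The \textbf{profile} of a tame path from $o$ is the configuration that records, for each $i$, how many times each edge of level $i$ is used. It determines the length, endpoint and label of the path, as well as the numbers $\ell_h$. We check that four properties are definable.

\emph{Being a profile.} By Euler's theorem, a configuration with at most $K$ edges at each level is the profile of a path from $o$ to $y$ exactly when two conditions hold. First, outdegree minus indegree equals $\delta_o-\delta_y$. Second, every finite set of vertices that contains $o$ and is closed under following used edges contains the initial vertices of all used edges. Both conditions are definable.

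\emph{Equivalence.} By Lemma \ref{carry}, the labels $\sum t^id_i$ and $\sum t^id_i'$ of two profiles agree exactly when there is a finitely supported sequence $(c_i)$, with values in a fixed finite subset of $N$, such that $c_i=t^{-1}c_{i-1}+d_i-d_i'$ for all $i$. This is definable, and so is equality of endpoints.

\emph{Being geodesic.} For profiles $w,w'$ put $\Delta_i=\ell_i(w)-\ell_i(w')$. We claim that $w$ is not geodesic if and only if there are an equivalent profile $w'$ and an integer $h$ such that $|\Delta_i|\le C$ for all $i<h$, and
\begin{itemize}
\item either $\Delta_h>C$,
\item or $\Delta_h>0$ and both profiles are blank above $h$.
\end{itemize}
In the first case $w$ is not geodesic by Lemma \ref{exchange}, and in the second $w'$ is shorter. Conversely, suppose that $w$ is not geodesic, and let $w'$ be an equivalent geodesic profile. Lemma \ref{exchange} gives $\Delta_i\ge-C$ for all $i$, and $\Delta_i>0$ for large $i$. Take the first $h$ with $\Delta_h>C$, or a large $h$ if there is none. This proves the claim. The sequence $(\Delta_i)_{i\le h}$ in the claim is bounded and finitely supported, and its increments are determined by $w(i)$ and $w'(i)$. So the condition is definable.

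\emph{Being least.} Order the alphabet, and compare two configurations at the lowest level where they differ. This order is definable. So is the property of being least in the finite set of geodesic profiles equivalent to a given one.

We obtain a regular language in bijection with $G$. Give each letter the weight equal to the number of edges it records, so that the weight of a word is the length of the corresponding element. Take a deterministic automaton for the language in which every state lies on an accepting path. Let $\mathbf M(X)$ be its transition matrix, with a letter of weight $j$ contributing $X^j$. Since spheres in $G$ are finite, no cycle has weight zero, so $\mathbf M(0)$ is nilpotent. The series $\sum_{g\in G}X^{\|g\|}$ is a sum of entries of $(1-\mathbf M(X))^{-1}$. It is therefore rational, and dividing it by $1-X$ gives the growth series.
\end{proof}

\section{Growth series in the unipotent case}

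\subsection{Presburger sets}
A \textbf{Presburger set} in $\Z^d$ is a Boolean combination of sets defined by rational linear inequalities and congruences. These sets are closed under projection. Each is a finite disjoint union of \textbf{linear sets} $x_0+\N e_1+\dots+\N e_r$ with the $e_j$ linearly independent \cite{GS66,ES69}.

Suppose that $E$ is a Presburger set of points $(n,x)$ with $n\ge0$, finite for each $n$, and that $f$ is a polynomial. Summing over each linear set shows that $\sum_Ef(n,x)X^n$ is rational; see also \cite{Be87}. The next lemma extends this to certain maxima.

\begin{lemma}\label{compete}
Let $E_1,\dots,E_m$ be Presburger sets of pairs $(\beta,x)$, where the first coordinate of $\beta$ is $n\ge0$ and all coordinates are $O(n+1)$. Let $z_1,\dots,z_m$ be polynomials over $\mathbb Q$ of degree at most $2$. Suppose that
\[
z_i(\beta,x)-z_j(\beta,x')=o(n^2)
\]
uniformly for $(\beta,x)\in E_i$ and $(\beta,x')\in E_j$. Let $W(\beta)$ be the largest value $z_j(\beta,x)$ with $(\beta,x)\in E_j$. Then $\sum_{\beta\in Z}W(\beta)X^n$ is rational for every Presburger set $Z$ on which $W$ is defined.
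\end{lemma}

\begin{proof}
Decompose the set of triples $(\beta,x,x')$ for $E_i$ and $E_j$ into linear sets. On each of them, $z_i-z_j$ is a polynomial of degree at most $2$ on $\N^r$. Its quadratic part vanishes along every ray, so it is affine. Hence the comparison of $z_i$ with $z_j$ is a Presburger condition. The pairs $(\beta,x)$ that attain $W(\beta)$, with ties broken by index and then lexicographically, thus form Presburger sets. Sum the $z_j$ over these sets.
\end{proof}

\subsection{Rearranging words}
Let $\omega$ be the determinant form on $\R^2$. Let $H=\Z^2\times\Z$ with the product
\[
(p,z)(p',z')=(p+p',\,z+z'+\omega(p,p')).
\]
The assignment $t\mapsto((k,0),0)$, $b\mapsto((0,1),0)$, $a\mapsto((0,0),2)$ embeds $G_{A_k}$ in $H$. Adding the identity to $S$ gives $V(n;S)=|S^n|$. So case (iii) reduces to the following statement.

\begin{proposition}\label{nil}
Let $S\subset H$ be a finite symmetric set containing the identity, whose projection $T\subset\Z^2$ spans $\R^2$. Then $\sum|S^n|X^n$ is rational.
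\end{proposition}

The \textbf{type} of a letter $s\in S$ is its projection $\bar s\in T$. A word $w$ with letters $(v_1,z_1),\dots,(v_n,z_n)$ has \textbf{endpoint} $p=\sum v_i$, \textbf{area} $\ar(w)=\sum_{i<j}\omega(v_i,v_j)$, and \textbf{height} $z=\ar(w)+\sum z_i$. It represents $(p,z)$. Here $\ar(w)$ is twice the signed area enclosed by the projected path and its chord. Fix an integer $\Lambda$ with $|z_i|\le\Lambda$ for all letters. Rearranging a word preserves $n$, $p$ and $\sum z_i$, and reversing it negates the area. Inserting or deleting a factor $s^M$ changes the height by a multiple of $M$.

Fix an order on $S$. A word is \textbf{$M$-gathered} if, for each type $v$, all but fewer than $M$ of its letters of type $v$ are consecutive and sorted. We call this factor the \textbf{run} of $v$. The $M$-gathered words fall into finitely many \textbf{patterns} $s_1^{x_1}\cdots s_r^{x_r}$, with exponent $1$ for the letters outside the runs. On each pattern, $n$ and $p$ are linear in $x$ and the height is quadratic.

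\begin{lemma}\label{gather}
Every word $w$ has an $M$-gathered rearrangement $w'$ such that $\ar(w')-\ar(w)$ is a nonnegative multiple of $M$.
\end{lemma}

\begin{proof}
We treat the types one at a time. Delete the letters of type $v$, and let $\gamma_0,\gamma_1,\dots$ be the vertices of the remaining projected path. A letter of type $v$ placed at $\gamma_j$ contributes $2\omega(\gamma_j,v)$ plus a constant to the area, wherever the other letters of type $v$ are placed. Choose $j$ to maximize this contribution. The contribution is affine along each run formed earlier, so we can avoid the interiors of those runs.

By the pigeonhole principle, any $M$ letters of type $v$ located elsewhere contain a nonempty subset whose transfer to $\gamma_j$ changes the area by a multiple of $M$. This change is nonnegative. Repeat until fewer than $M$ letters remain elsewhere, and sort the run.
\end{proof}

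Let $M_0$ be a positive common multiple of the nonzero numbers $2\omega(v,v')$ with $v,v'\in T$. A \textbf{block} is a factor $s^{M_0}$. An $M_0$-gathered word can be cut into blocks and at most $c=2M_0|S|$ \textbf{loose} letters. A word is \textbf{$L$-thick} if there are two linearly independent types that each occur at least $L$ times.

\begin{lemma}\label{fill}
There are constants $L$ and $C_0$ with the following property. If $w$ is $L$-thick, $\alpha\equiv\ar(w)\pmod{M_0}$, and either $0\le\alpha\le\ar(w)-C_0$ or $\ar(w)+C_0\le\alpha\le0$, then some rearrangement of $w$ has area $\alpha$.
\end{lemma}

\begin{proof}
By reversal it suffices to treat the first case. By Lemma \ref{gather}, we may assume that $w$ is $M_0$-gathered. Let $\kappa$ be a large multiple of $M_0$, and put $L=\kappa+c$. Call a run of nonzero type long if its blocks contain at least $\kappa$ letters. There are two long runs of independent types $v,v'$ with no long run between them. The number of letters of nonzero type between these runs is bounded in terms of $\kappa$.

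Move blocks from the two runs together to form a factor $g$, made of $\kappa$ letters of type $v$ followed by $\kappa$ letters of type $v'$. This changes the area by a multiple of $M_0$ that is bounded in terms of $\kappa$. Adjacent swaps within $g$ take its area from $\kappa^2\omega(v,v')$ to $-\kappa^2\omega(v,v')$ in steps of $2\omega(v,v')$. So the rearrangements of $g$ realize every multiple of $M_0$ in $[-\kappa^2,\kappa^2]$.

Let $\alpha'$ be the area of the whole word minus the area of $g$. It does not depend on the order inside $g$, and it is congruent to $\alpha$. For a suitable $C_0=C_0(\kappa)$, we have $\alpha'\ge\alpha$ at this stage.

Now regard $g$, the remaining blocks and the loose letters as units. Transpose adjacent units, but never two loose letters. Each transposition changes $\alpha'$ by a multiple of $M_0$ of size at most $c'\kappa$, where $c'$ is independent of $\kappa$. We can reach both $u_1\cdots u_j\lambda$ and $\lambda u_j\cdots u_1$, where $\lambda$ is the word of loose letters and the $u_i$ are the other units. The values of $\alpha'$ for these two words add up to $2\ar(\lambda)$. After enlarging $c'$, one of them is therefore at most $c'$. On the way to it, $\alpha'$ comes within $c'\kappa$ of $\alpha$. If $\kappa\ge c'$, rearranging $g$ at that moment gives area exactly $\alpha$.
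\end{proof}

\begin{lemma}\label{zone}
For every integer $C$, the set of triples $(n,p,z)$ with $(p,z)\in S^n$ and $|z|\le Cn$ is Presburger.
\end{lemma}

\begin{proof}
Fix a large $L'\ge L$. In a word that is not $L'$-thick, all but boundedly many letters have types on a single line, and those letters commute. The triples of all such words are therefore obtained from finitely many patterns whose unbounded exponents belong to letters with types on one line. The height is affine on these patterns, so they give a Presburger set of triples.

By Lemma \ref{gather}, the triples $(n,p,z\bmod M_0)$ of $L'$-thick words also form a Presburger set. It remains to show that, for such a triple, every height in the residue class with $|z|\le Cn$ occurs.

Take an $M_0$-gathered $L'$-thick word with this triple. If $0$ is its most frequent type, replace the blocks of type $0$, two at a time, by $s^{M_0}s^{-M_0}$ for a fixed $s$ with $\bar s\neq0$. This preserves the triple and the thickness. In either case, the blocks now contain at least $n/(4|T|)$ letters of some type $v\ne0$, and at least $L'-c$ letters of some type $v'$ independent of $v$.

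Arrange the word as $u_1\cdots u_j\lambda$, with the blocks of type $v$ next to those of type $v'$, and write its area as $\ar(\lambda)+\theta$. Swapping the two groups of blocks changes $\theta$ by at least $2n(L'-c)/(4|T|)$. So we may assume that $|\theta|\ge n(L'-c)/(4|T|)$. The word $\lambda u_j\cdots u_1$ has area $\ar(\lambda)-\theta$, in the same class modulo $M_0$. For large $L'$, these two areas have opposite signs and absolute values greater than $(C+\Lambda)n+C_0$. Lemma \ref{fill} then supplies all the required heights.
\end{proof}

\subsection{Maximal heights}
Fix a multiple $M\ge C_0$ of $M_0$. Let $W(n,p,r)$ be the largest $z\equiv r\pmod M$ with $(p,z)\in S^n$.

We use Busemann's isoperimetric theorem \cite{Bu47} for the norm whose unit ball is the convex hull of $T$. It states that the counterclockwise boundary of any polygon
\[
\Omega=\{x:\omega(x-x_0,v)\le\mu\text{ for all }v\in T\},\qquad\mu>0,
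\]
has the largest signed area among closed polygonal curves of at most its length. Curves that are not convex are included, since sorting the edges by direction does not decrease the signed area.

\begin{lemma}\label{maxima}
The series $\sum W(n,p,r)X^n$ is rational when summed over any Presburger set of triples $(n,p,r)$, $0\le r<M$, on which $W$ is defined.
\end{lemma}

\begin{proof}
Fix an $M$-gathered pattern $s_1^{x_1}\cdots s_m^{x_m}$, and put $\gamma_i=\sum_{j\le i}x_j\bar s_j$. For $J\subset\{1,\dots,m\}$, consider the cone of real vectors $(y_{i,s})$, with $0\le i\le m$ and $s\in S$, such that
\[
\sum y_{i,s}=0,\qquad\sum y_{i,s}\bar s=0,\qquad y_{i,s}\ge0\ \text{ unless $i\in J$ and $s=s_i$}.
\]
Choose finitely many integral generators for each of these cones. A generator $y$ defines a \textbf{move}, which inserts $My_{i,s}$ copies of $s$ after the $i$th power, in a fixed order. A negative number means deletion from that power, and the move is allowed if there are enough letters to delete. A move preserves $n$, $p$ and the height modulo $M$. It changes the height by an affine function of $x$ of the form
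\begin{equation}\label{firstorder}
2M\sum y_{i,s}\,\omega(\gamma_i,\bar s)+O(1).
\end{equation}

Call a gathered word \textbf{stable} if no allowed move increases its height and at most half of its letters have type $0$. This is a Presburger condition on $x$.

For large $n$, each value $W(n,p,r)$ is attained by a stable word. Indeed, it is attained by a gathered word, by Lemma \ref{gather}, and no move improves that word. Suppose that more than half of its letters had type $0$. Take a multiple $j$ of $M$ close to $n/10$. Delete $4j$ letters of type $0$, in groups of $M$ equal letters, and append a commutator $s^js'^js^{-j}s'^{-j}$ with $\omega(\bar s,\bar s')>0$. The height would increase by a multiple of $M$ that is at least $2j^2-\Lambda n>0$.

By Lemma \ref{compete}, it now suffices to show that stable words with the same $n$ and $p$ have heights differing by $o(n^2)$. Consider stable words in one pattern with $n\to\infty$ and $x/n\to\xi$. Their projected paths, scaled by $1/n$, converge to a nonconstant polygonal path $\gamma$, and $z/n^2\to\ar(\gamma)=\int\omega(\gamma,d\gamma)$. By compactness, we only need to show that $\ar(\gamma)$ is determined by the endpoint of $\gamma$.

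Let $\gamma_i$ now denote the vertices of $\gamma$, and let $J=\{i:\xi_i>0\}$. All moves for $J$ are eventually allowed. By \eqref{firstorder}, the form $\sum y_{i,s}\omega(\gamma_i,\bar s)$ is nonpositive on the cone for $J$. Farkas' lemma gives $x_0\in\R^2$ and $\mu\in\R$ such that
\[
\omega(\gamma_i-x_0,\bar s)\le\mu\quad\text{for all $i$ and $s$},
\]
with equality when $i\in J$ and $s=s_i$. Since $T=-T$ spans the plane and $\gamma$ is nonconstant, $\mu>0$.

The equalities say that every segment of $\gamma$ runs counterclockwise along a side of $\Omega$. The velocity along that side is the corresponding vertex of the convex hull of $T$. In particular, $\gamma$ has length $1$. Each type has only one run, so $\gamma$ never returns to a side that it has left. Thus $\gamma$ is an arc of $\partial\Omega$ that goes around at most once.

Any polygonal path of length at most $1$ with the same endpoints can be closed up by the rest of $\partial\Omega$. Busemann's theorem then shows that its area is at most $\ar(\gamma)$. So $\ar(\gamma)$ is the maximal area of such paths, which depends only on the endpoint.
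\end{proof}

\begin{proof}[Proof of Proposition \ref{nil}]
Words that are not $L$-thick have area $O(n)$. So there is an integer $C_1$ such that every word of height $z>C_1n$ is $L$-thick and has area at least $M$. By Lemma \ref{fill}, if $(p,z)\in S^n$ and $z>C_1n$, then $(p,z-M)\in S^n$. The number of elements of $S^n$ with height greater than $C_1n$ is therefore
\[
\sum_{\substack{(p,z)\in S^n\\ C_1n<z\le C_1n+M}}\Bigl(1+\frac{W(n,p,z\bmod M)-z}{M}\Bigr).
\]
This has a rational generating function by Lemmas \ref{zone} and \ref{maxima}. Taking inverses shows that equally many elements have height less than $-C_1n$. The remaining elements are counted by Lemma \ref{zone}.
\end{proof}

\section{Growth series in the exceptional case}

Let $A=-A_k$ with $k\ge1$. Put $s=tb^{-1}t$, and consider the symmetric generating set
\[
S=\{a^jg:\ |j|\le J,\ g\in\{1,t^{\pm1},s^{\pm1}\}\}.
\]

\begin{proposition}\label{irr}
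For all sufficiently large $J$, the growth series of $G_A$ with respect to $S$ is transcendental.
\end{proposition}

We will show that $V(n;S)$ differs from a linearly recursive sequence by a term that is at least of order $n^{5/2}$ but is $o(n^3)$. This term comes from endpoints for which the best polygon has a side of length $O(\sqrt n)$. Omitting that side saves letters and so gains area.

\subsection{Routes}
Give the element $(za+xb,t^y)$ the coordinates $(x,y,z)$. We have $A^ya=(-1)^ya$ and $A^yb=(-1)^y(b+kya)$. Right multiplication by $t$ moves $(x,y)$ by $(0,1)$, and right multiplication by $s$ moves it by $((-1)^y,2)$. In both cases $z$ changes by $k\int y\,dx$, taken along the straight segment. Multiplication by $a^j$ changes $z$ by $\pm j$.

Put $u=(y+2x)/4$ and $v=(y-2x)/4$. In these coordinates, a word in $s^{\pm1}$ and $t^{\pm1}$ traces a path from the origin that we call a \textbf{route}. A route starts in horizontal mode, and it has three kinds of steps:
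\begin{itemize}
\item in horizontal mode ($y$ even), a unit step right or left;
\item in vertical mode ($y$ odd), a unit step up or down;
\item in either mode, a \textbf{switch} $\pm(\frac14,\frac14)$, which changes the mode.
\end{itemize}
Let $I(\gamma)=\int_\gamma u\,dv$. Since $y\,dx=d(u^2-v^2+2uv)-4u\,dv$, the integral $k\int_\gamma y\,dx$ equals $-4kI(\gamma)$ plus a function of the endpoint.

Let $B_n$ be the set of endpoints $p=(p_1,p_2)$ of routes with at most $n$ steps. Let $I^+(p,n)$ and $I^-(p,n)$ be the largest and smallest values of $I$ on these routes. When we speak of Presburger sets, coordinates are multiplied by $4$.

\begin{lemma}\label{nogaps}
The set $\{(n,p):p\in B_n\}$ is Presburger. For large $J$,
\[
V(n;S)=\sum_{p\in B_n}\bigl(4k\,(I^+(p,n)-I^-(p,n))+2Jn+1\bigr).
\]
\end{lemma}

\begin{proof}
Take a route to $p$ with at most $n$ steps. One at a time, move its horizontal steps to the beginning and its vertical steps to just after the first switch. Cancel adjacent opposite steps among the horizontal steps, among the vertical steps, and among the later switches. Replace any four equal later switches by one horizontal and one vertical step, placed as before.

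None of these operations increases the number of steps, and each changes $I$ by $O(n)$. We end with a route made of two straight runs and at most four switches. This proves the first claim. The final route has $I=p_1p_2+O(n)$. Hence the values of $I$ on routes to $p$ with at most $n$ steps have gaps $O(n)$, with an absolute constant.

The elements of $S^n$ over $p$ are those with $|z-k\int_\gamma y\,dx|\le Jn$ for one of these routes $\gamma$. When $J/k$ is large, these intervals of integers leave no gaps, which gives the formula.
\end{proof}

Divide the plane into four Presburger quadrants, and reflect each into the quadrant $p_1,p_2\ge0$. Reflection preserves $I^+-I^-$, but it may change the switches to $\pm(\frac14,-\frac14)$. Exchanging $u$ and $v$ turns $I$ into $p_1p_2-I$ and makes the initial mode vertical.

We therefore consider four \textbf{models}, according to the direction of the switches and the initial mode. In each model, write $W(p,n)$ for the maximum of $I$. On each quadrant, $I^+-I^-$ is the sum of two such maxima minus $p_1p_2$.

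\begin{lemma}\label{error}
Fix a model and a Presburger subset $Z$ of the closed first quadrant. Then
\[
\sum_{p\in Z\cap B_n}W(p,n)=a_n+e_n,
\]
where $\sum a_nX^n$ is rational and $-O(n^2)\le e_n\le o(n^3)$. In the original model, if $Z$ contains the open quadrant, then $e_n\ge cn^{5/2}$ for some $c>0$ and all large $n$.
\end{lemma}

\begin{proof}
\emph{Step 1: an upper bound.} For real $n\ge p_1+p_2$, put $m=(n+p_1+p_2)/2$ and
\[
Q(p,n)=\max\{RU:\ R+U=m,\ R\ge p_1,\ U\ge p_2\}.
\]
Let $(R^*,U^*)$ be the maximizer, and put $L^*=R^*-p_1$ and $D^*=U^*-p_2$. These are piecewise linear functions of $(p,n)$, and $R^*=U^*=m/2$ when $p_1,p_2\le m/2$. Since $\partial Q/\partial m=\max(R^*,U^*)\ge m/2$, we have
\begin{equation}\label{slope}
Q(p,n)-Q(p,n')\ge n(n-n')/16\qquad(p_1+p_2\le n'\le n).
\end{equation}

Consider a path to $p$ made of four segments going right, left, up and down, of lengths $R,L,U,D$, in some order. Let $[R\prec U]$ be $1$ if the right segment precedes the up segment and $0$ otherwise, and similarly for the other pairs. Then
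\begin{equation}\label{four}
I=[R\prec U]RU-[R\prec D]RD-[L\prec U]LU+[L\prec D]LD.
\end{equation}
We have $R\ge L$ and $U\ge D$. Moreover, $R\prec U$ and $L\prec D$ together force $R\prec D$ or $L\prec U$. It follows that $I\le RU$. When $p_1,p_2>0$, equality holds exactly when the nonzero segments occur in the order down, right, up, left.

In a route, replace each switch by two axis-parallel segments of length $\frac14$, in an order that does not decrease $I$. Then apply Lemma \ref{gather} with $M=1$. We conclude that a route with $j$ steps, $\sigma$ of which are switches, satisfies
\begin{equation}\label{upper}
I\le Q(p,j-\sigma/2).
\end{equation}

\emph{Step 2: standard routes.} Fix a large constant $C$. Call a route to $p$ with at most $n$ steps \textbf{standard} if it has at most $C$ switches and its unit steps form four straight runs, possibly empty, in the order down, right, up, left, with lengths within $C$ of $D^*,R^*,U^*,L^*$. Standard routes have $I=Q(p,n)+O(n)$.

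Call $p\in B_n$ \textbf{inner} if $p_1+p_2\le n-30$. Such a point is reached by a standard route. To see this, choose between four and seven equal switches whose sum is congruent to $p$ modulo $\Z^2$. The modes vertical, horizontal, vertical, horizontal then occur in this order. Since $L^*+D^*=(n-p_1-p_2)/2\ge15$, we can choose left and down runs of lengths at least $2$, within $O(1)$ of $L^*$ and $D^*$, whose lengths add up to at most $L^*+D^*-4$. The other two runs are determined by $p$, and the route has at most $n$ steps.

This construction gives $W\ge Q-O(n)$ with an absolute constant. By \eqref{slope} and \eqref{upper}, an optimal route to an inner point has $O(1)$ switches and $n-O(1)$ steps, again with absolute constants.

Let $W_0(p,n)$ be the maximum of $I$ over standard routes. At inner points, $0\le W-W_0=O(n)$. Standard routes are described by finitely many Presburger sets of run lengths, on each of which $I$ is quadratic. By Lemma \ref{compete}, the sum of $W_0$ over the inner points of $Z$ has a rational generating function.

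\emph{Step 3: generic points.} Fix $\delta>0$, and suppose that
\[
p_1,\quad p_2,\quad n-p_1-p_2,\quad|p_1-m/2|,\quad|p_2-m/2|
\]
are all at least $\delta n$. We claim that $W=W_0$ for large $n$, with $C$ independent of $\delta$.

As in Lemma \ref{gather}, all unit steps in one direction can be moved to a best position among those in the correct mode. So some optimal route has one run in each direction. The lengths of these runs satisfy
\[
R+U=m+O(1),\qquad R-L=p_1+O(1),\qquad U-D=p_2+O(1),
\]
and \eqref{four} holds up to $O(n)$. Since $I\ge Q-O(n)$, the lengths are within $o(n)$ of the starred values. For the same reason, the runs with nonzero starred length occur in the order down, right, up, left.

Consider trading one left and one right step for one up and one down step, or the reverse.
\begin{itemize}
\item If $L^*,D^*>0$, the two trades change $I$ by $\pm(R-U)+O(1)$. Optimality gives $R-U=O(1)$.
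\item If $L^*=0$, then $R^*-U^*\ge2\delta n$. Were $L>0$, the first trade would increase $I$ by at least $R^*-U^*-o(n)>0$. So $L=0$.
\item If $D^*=0$, the reverse trade shows in the same way that $D=0$.
\end{itemize}
In each case the four lengths are within an absolute constant of the starred values. The route is therefore standard if $C$ was chosen large enough, which proves the claim.

Only $O(\delta n^2)$ points are excluded, and $\delta$ is arbitrary. Hence the sum of $W-W_0$ over the inner points is nonnegative and $o(n^3)$.

\emph{Step 4: the boundary.} There are $O(n)$ points $p\in B_n$ in the quadrant that are not inner. A route to such a point with at most $n$ steps has $O(1)$ switches, left steps and down steps. So it has $I\le p_1p_2+O(n)$.

Suppose that one of these routes has a switch from horizontal to vertical mode. Moving all horizontal steps just before that switch, and all vertical steps just after it, gives $W=p_1p_2+O(n)$. If there is no such route, then no horizontal step ever precedes a vertical step, and $W=O(n)$. The number of switches is bounded, so these two cases are distinguished by a Presburger condition. Thus the boundary contributes a sequence with rational generating function, plus $O(n^2)$. This proves the first assertion of the lemma.

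\emph{Step 5: a gain of order $n^{5/2}$.} In the original model, take nonnegative integers with
\[
R+U+L+2=n,\qquad n/10\le L\le n/5,\qquad 2C\le R-U\le\sqrt n/10 .
\]
For large $n$ there are at least $c'n^{3/2}$ choices, with $c'>0$. Consider the route that takes $R$ steps right, the switch $(\frac14,\frac14)$, $U$ steps up, the switch $-(\frac14,\frac14)$, and $L$ steps left. Its endpoint $p=(R-L,U)$ is an inner point of the open quadrant, and different choices give different points. The contributions of the two switches to $I$ cancel, so
\[
W(p,n)\ge\Bigl(R+\frac14\Bigr)U=\frac{(R+U)^2}{4}-\frac{(R-U)^2}{4}+\frac U4 .
\]

Here $m=R+U+1$, and both $m/2-p_1$ and $m/2-p_2$ exceed $C$. So every standard route to $p$ has four nonempty runs. It starts in horizontal mode and its first run is vertical, so it has at least four switches. By \eqref{upper},
\[
W_0(p,n)\le Q(p,n-2)\le\frac{(m-1)^2}{4}=\frac{(R+U)^2}{4}.
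\]
For large $n$ we have $U\ge n/3$, and hence $W-W_0\ge n/20$ at each of these points. Since $W\ge W_0$ at all inner points, the second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{irr}]
By Lemmas \ref{nogaps} and \ref{error}, we can write $V(n;S)=a_n+e_n$, where $\sum a_nX^n$ is rational, $e_n=o(n^3)$, and $e_n\ge cn^{5/2}$ for some $c>0$ and all large $n$. Suppose that the growth series is rational. Then so is $\sum e_nX^n$. Since $e_n=o(n^3)$, this function has no poles inside the unit circle, and its poles on the circle have order at most $3$. Hence $e_n=O(n^2)$, a contradiction.

By Fatou's theorem \cite{Fa06}, a power series with integer coefficients that converges in the open unit disc is either rational or transcendental. Since $V(n;S)$ grows polynomially, the growth series is transcendental. This also completes the proof of Theorem \ref{main}.
\end{proof}

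\end{document}
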